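\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cA{\mathcal{A}}
\def\la{\langle}
\def\ra{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A tau function for ILW]{A tau function for the intermediate long wave equation and the resolution of its solutions into solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the intermediate long wave equation on the line by inverse scattering, for real Schwartz data of any size, and express the solution through a Fredholm determinant. We deduce the soliton resolution conjecture for these data: every solution is a finite sum of solitons plus a remainder which tends uniformly to zero.
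\end{abstract}
\maketitle

\section*{Introduction}

The intermediate long wave equation (ILW)
\begin{equation}\label{ilw}
u_t=\big(D\coth(D/2)-2\big)u_x-2uu_x,\qquad D=-i\partial_x,
\end{equation}
was introduced in \cite{Jos,KKD} to describe internal waves in a fluid of finite depth. We have scaled the depth to $1/2$. Its shallow and deep limits are the KdV and Benjamin--Ono equations, and its solitons are $Q_\kappa(x-v(\kappa)t)$, where
\[
Q_\kappa(x)=\frac{2\kappa\sin\kappa}{\cosh2\kappa x+\cos\kappa},\qquad v(\kappa)=2-2\kappa\cot\kappa,\qquad 0<\kappa<\pi .
\]

Multisoliton solutions \cite{Mat}, a Lax pair and a formal inverse scattering scheme \cite{KAS} have been known for more than forty years. Two problems were left open, see the survey \cite{Sau}. The first is to justify the scheme for large data. The second is to prove that a localized solution splits into solitons and a decaying remainder. For KdV the emergence of solitons is classical \cite{ES}. For Benjamin--Ono soliton resolution was recently obtained in \cite{GGM}, from an explicit solution formula special to that equation. For ILW the closest results known to us are the direct scattering theory for small potentials \cite{Kli}, decay in certain regions along sequences of times \cite{MPS}, dispersive decay of small solutions on long but finite time intervals \cite{IS}, and a priori bounds derived from the self-adjoint Lax operator \cite{HKV}.

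In this work we solve both problems for real Schwartz data, with no assumption of smallness or genericity. We construct from the scattering data a Fredholm determinant $\tau$ with
\[
u(x,t)=-i\,\partial_x\log\frac{\tau(x+i/2,t)}{\tau(x-i/2,t)}
\]
(Theorems~\ref{t:tau} and~\ref{t:ist}). We then prove that $u$ differs from a sum of solitons, with explicit parameters and positions, by a function that tends to zero uniformly on the line (Theorem~\ref{t:res}).

Our plan comes from the treatment of the extended bigraded Toda hierarchy by Carlet and van de Leur \cite{CvdL}, who build on Milanov \cite{Mil}. They work with operators containing both a shift and a derivative in $x$, read the wave functions as symbols of such operators, turn the Hirota equation into an operator identity, and recover the tau function from the symbols. The Lax operator of ILW belongs to the same algebra: formally it is a combination of a Toda Lax operator and its logarithm, as Buryak and Rossi showed \cite{BR}. We carry out this plan analytically, using none of the formal theorems. The new feature concerns the monodromy of the logarithm of the spectral parameter. In \cite{CvdL} it cancels, while here it produces a jump, which is the reflection coefficient. The operator form of the bilinear identity then becomes a variational principle, which controls the radiation without any steepest descent analysis.

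The paper is organized as follows. In section 1 we construct the wave function and the scattering data. In section 2 we pass to the tau function and prove the bilinear identity. Section 3 contains the Sato equation and the evolution of the data. In section 4 we prove soliton resolution.

\section{The wave function of the Lax operator}

In sections 1 and 2, $u$ is a fixed real function in the Schwartz space $\cS$. We write $\la\phi,\chi\ra=\int\bar\phi\chi$, $\hat\phi(\xi)=\int\phi e^{-i\xi x}dx$, $e_\xi(x)=e^{i\xi x}$ and $\la x\ra=(1+x^2)^{1/2}$. An integral or convolution operator is denoted by the same letter as its kernel.

\subsection{The Lax operator}
Let $\Lambda=e^{-D}$, the shift $x\mapsto x+i$, and
\[
h(\xi)=\xi+e^{-\xi}-1,\qquad H_0=h(D)=D+\Lambda-1,\qquad H=H_0-u .
\]
Both operators are self-adjoint on the intersection of the domains of $D$ and $\Lambda$. Let $g_\mu$ be the kernel of $(H_0-\mu)^{-1}$. Throughout, $\lambda=h(\xi)$ and $\zeta=e^{-\xi}$.

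For real $\xi$ let $\xi^*$ be the other real solution of $h(\xi^*)=h(\xi)$, with $0^*=0$. Then
\[
k=\xi^*-\xi,\qquad \zeta=\frac{k}{1-e^{-k}},\qquad J=-\frac{d\xi^*}{d\xi}=-\frac{h'(\xi)}{h'(\xi^*)}>0 .
\]
Thus $k$ is a global coordinate on $\R$, in which the involution is $k\mapsto-k$. The functions $\xi,\xi^*,\zeta,\zeta^*,J^{\pm1}$ and their derivatives grow at most polynomially in $k$. We call a function of $\xi$ \emph{rapid} if it is a Schwartz function of $k$. We put
\begin{equation}\label{omega}
\omega(k)=(1-\zeta)^2-(1-\zeta^*)^2=k\big(k\coth(k/2)-2\big).
\end{equation}
Its derivative $\omega'$ is even, and positive for $k\ne0$.

Let $\Sigma=\{0\le\Im\xi\le\pi\}$. In the interior $\Im h'>0$, so $h$ is injective there. An interior point has real $h$ exactly when
\begin{equation}\label{curve}
\zeta=\kappa\cot\kappa-i\kappa,\qquad \kappa=\Im\xi,
\end{equation}
and then $h<0$. The map $h$ is proper on $\Sigma$ and sends the boundary lines onto $[0,\infty)$ and $\R+i\pi$. Hence it maps the interior onto $\{\Im\lambda<\pi\}\setminus[0,\infty)$. Since $h(\bar\xi)=\overline{h(\xi)}$ and $h(\xi+2\pi i)=h(\xi)+2\pi i$, this locates the roots of $h(\eta)=\lambda$ for $\xi\in\Sigma$. Apart from $\xi$ there is none with $0<\Im\eta\le2\pi$. If $|\Im\lambda|<\pi$ there is exactly one further root with $-\pi\le\Im\eta\le0$, the continuation of $\xi^*$.

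\subsection{The Green function}
For $\xi\in\Sigma$ define
\begin{equation}\label{G}
G_\xi(x)=\frac{e^{-i\xi x}}{2\pi}\int_{\R+2\pi i}\frac{e^{i\eta x}\,d\eta}{h(\eta)-\lambda}=e^{-i(\xi-2\pi i)x}g_{\lambda-2\pi i}(x).
\end{equation}
Moving the contour shows that $\hat G_\xi(\eta)=1/p(\eta+i0)$, where $p(\eta)=\eta+\zeta(e^{-\eta}-1)$, and that
\begin{equation}\label{G2}
G_\xi(x)=e^{-i\xi x}g_\lambda(x)-i/h'(\xi)\qquad(\Im\xi>0).
\end{equation}

\begin{lemma}\label{l:green}
The norms of $e^{\pi x}G_\xi$ in $L^2(0,\infty)$ and of $\la x\ra^{-2}G_\xi$ in $L^2(\R)$ are bounded on $\Sigma$. The map $\xi\mapsto\la x\ra^{-j-2}G_\xi\in L^2$ is of class $C^j$ on $\Sigma$ and holomorphic inside. On $\R$ its $j$-th derivative grows at most polynomially in $k$.
\end{lemma}
\begin{proof}
By Plancherel's theorem $\|g_\mu\|_2$ is bounded for $|\Im\mu|\ge1$. For $x>0$ we use \eqref{G}. For $x<0$ and $|\Im\lambda|\ge1$ we use \eqref{G2}, where $|e^{-i\xi x}|\le1$ and $h'(\xi)$ stays away from zero. For $x<0$ and $|\Im\lambda|\le2$ we use
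\[
G_\xi(x)=-\frac{i}{h'(\xi)}-\frac{ie^{ikx}}{h'(\xi^*)}+\frac{e^{-i\xi x}}{2\pi}\int_{\R-i\pi}\frac{e^{i\eta x}\,d\eta}{h(\eta)-\lambda}.
\]
On the contour $h+i\pi$ is real with derivative at least $1$, so the last term is bounded in $L^2(-\infty,0)$. Also $|e^{ikx}|\le1$, because $\Im k\le0$. Near $\xi=0$ the functions $1/h'(\xi)+1/h'(\xi^*)$ and $k/h'(\xi^*)$ are holomorphic, and $(e^{ikx}-1)/k=ix\int_0^1e^{ikxs}ds$. So there the $j$-th derivative of the sum of the first two terms is $O(\la x\ra^{j+1})$. The remaining claims follow by differentiating the three formulas.
\end{proof}

\subsection{Wave functions}

\begin{lemma}\label{l:inv}
For each $s\ge2$ the operator $1-G_\xi u$ is invertible on $\la x\ra^sL^2$, with inverse bounded uniformly in $\xi\in\Sigma$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:green} and the inequality $\la x\ra^{-1}\le2\la y\ra/\la x-y\ra$, the Hilbert--Schmidt norm of $Y=G_\xi u$ on this space is bounded. So is that of $Y_0=g_\mu u$ on $L^2$, where $\mu=\lambda-2\pi i$. For $n\ge2$ the traces of $Y^n$ and $Y_0^n$ are given by the same absolutely convergent integral, since the exponentials in \eqref{G} cancel around a cycle. Hence $\det_2(1-Y)=\det_2(1-Y_0)$.

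Now $(1-Y_0)^{-1}=1+(H-\mu)^{-1}u$ has norm at most $1+\|u\|_\infty/\pi$, because $H$ is self-adjoint and $\Im\mu\le-\pi$. So it equals $1+Y_1$ with $\|Y_1\|_2$ bounded. From
\[
{\det}_2(1-Y_0)\,{\det}_2(1+Y_1)=e^{-\operatorname{tr}Y_0Y_1},\qquad |{\det}_2(1+Y_1)|\le e^{\|Y_1\|_2^2/2}
\]
we get a uniform lower bound for $|\det_2(1-Y)|$. We conclude by Carleman's inequality $\|(1-Y)^{-1}\|\,|\det_2(1-Y)|\le e^{(1+\|Y\|_2^2)/2}$, see \cite[XI.6]{DS}.
\end{proof}

Define the wave function $\psi$ and its symbol $m$ by
\[
m(\cdot,\xi)=(1-G_\xi u)^{-1}1,\qquad \psi_\xi(x)=e^{i\xi x}m(x,\xi).
\]
The symbol depends smoothly on $u$, and translating $u$ translates $m$. Hence every $x$-derivative of $m$ is bounded in $\la x\ra^2L^2$, and $um$ is bounded in $\cS$, uniformly in $\xi$. By Lemma~\ref{l:green}, $um$ is a smooth $\cS$-valued function on $\Sigma$. For real $\xi$ all the seminorms of $\partial_\xi^j(um)$ are $O(\la k\ra^l)$, with $l$ depending only on $j$. Moreover $m\to1$ as $x\to+\infty$, uniformly in $\xi$, and
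\begin{equation}\label{meq}
p(\eta)\,\hat m=\widehat{um}\quad\text{in the sense of distributions}.
\end{equation}

The functions $m(\cdot,\xi)$ form a precompact family for locally uniform convergence. By \eqref{meq}, a limit point as $\Re\xi\to-\infty$ has Fourier transform annihilated by $e^{-\eta}-1$, so it is constant. A limit point as $\Re\xi\to+\infty$ solves $Dm=um$. Therefore, uniformly in $\Im\xi$,
\begin{equation}\label{lim}
m\to1\quad(\Re\xi\to-\infty),\qquad m\to e^{-i\int_x^\infty u}\quad(\Re\xi\to+\infty).
\end{equation}

Put $G^\dagger_\xi(x)=\overline{G_\xi(-x)}$, and define the dual wave function by
\[
\check m=(1-G^\dagger_\xi u)^{-1}1,\qquad \check\psi_\xi=e^{i\bar\xi x}\check m .
\]
It is obtained from the potential $u(-x)$ by reflection and complex conjugation. So $\check m$ obeys the same bounds as $m$, and is antiholomorphic in $\xi$. Computing $\la u\check m,m\ra$ in two ways gives $\int u\check m=\overline{\int um}$. Set
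\[
a(\xi)=1-\frac{i}{h'(\xi)}\int um\,dx .
\]
Then $A=h'a$ is smooth on $\Sigma$, and by \eqref{lim} $|a|\to1$ at both ends of $\Sigma$.

On the line $\Im\xi=\pi$, formulas \eqref{G} and \eqref{G2} give $G_\xi=G_\xi^\dagger-i/h'(\xi)$. Hence $(1-G_\xi u)\check m=\bar a$, that is,
\begin{equation}\label{mid}
\check m=\bar a\,m\qquad(\Im\xi=\pi).
\end{equation}
In particular $a\neq0$ on this line.

\subsection{The reflection coefficient}
Let $\xi\ne0$ be real, and let the indices $\eta,\eta'$ run over $\{\xi,\xi^*\}$. The kernel $\cG=e^{i\xi x}G_\xi$ depends only on $\lambda$. We have $\psi_\eta=e_\eta+\cG u\psi_\eta$, $\check\psi_\eta=e_\eta+\cG^*u\check\psi_\eta$, and, by residues,
\begin{equation}\label{GG}
\cG^*-\cG=i\sum_\eta e_\eta\la e_\eta,\cdot\ra/h'(\eta).
\end{equation}
Put $T_{\eta\eta'}=\la e_\eta,u\psi_{\eta'}\ra$, $\Delta=\operatorname{diag}(h'(\eta))$ and $M=1-i\Delta^{-1}T$. The diagonal entries of $M$ are $a(\xi)$ and $a(\xi^*)$. Computing $\la u\psi_\eta,\psi_{\eta'}\ra$ in two ways gives $T^*-T=iT^*\Delta^{-1}T$, that is, $M^*\Delta M=\Delta$. As $\Delta$ is indefinite, $|a|\ge1$. Define
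\[
\rho(\xi)=-\frac{M_{\xi^*\xi}}{a(\xi^*)}=\frac{i}{A(\xi^*)}\int e^{-ikx}u(x)m(x,\xi)\,dx .
\]
Compare $M^{-1}=\Delta^{-1}M^*\Delta$ with Cramer's formula. We find that the first column of $M^{-1}$ is $\overline{a(\xi)}\,(1,\rho(\xi))^{t}$, and that
\begin{equation}\label{sym}
\overline{\rho(\xi)}=J\rho(\xi^*),\qquad r(\xi)^2:=\rho(\xi)\rho(\xi^*)=1-|a(\xi)|^{-2},
\end{equation}
where we take $r\ge0$. By \eqref{GG}, $(\psi_\xi,\psi_{\xi^*})=(\check\psi_\xi,\check\psi_{\xi^*})M$. Hence
\begin{equation}\label{jump}
\check\psi_\xi=\overline{a(\xi)}\,\big(\psi_\xi+\rho(\xi)\psi_{\xi^*}\big).
\end{equation}

On $\R$ we have $|A|\ge|h'|$. So either $A(0)\ne0$, or $A$ has a simple zero at $0$, and in the second case the numerator of $\rho$ also vanishes at $0$. In both cases $\rho$ is smooth and $1/a$ is continuous near $0$ in $\Sigma$. Integration by parts in $x$ shows that $\rho$ is rapid. By \eqref{sym},
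\begin{equation}\label{rbound}
1-r\ge c\,\xi^2/\la\xi\ra^2\quad\text{for some }c>0,\qquad \log(1-r)\in L^2(\R).
\end{equation}

\subsection{Bound states}
It follows that $a$ has finitely many zeros $\xi_1,\dots,\xi_d$, all interior to $\Sigma$, and that $1/a$ is bounded away from them. Let $\xi$ be interior, with $\lambda\notin\R$ and $a(\xi)\ne0$, and put $G'=G_\xi+i/h'(\xi)$. Then
\[
(H-\lambda)^{-1}=e^{i\xi x}(1-G'u)^{-1}G'e^{-i\xi x}
\]
between compactly supported functions. Indeed, with $u$ replaced by $\epsilon u$, both sides are meromorphic in $\epsilon$, and by \eqref{G2} they have the same Taylor series. Since $G'-G_\xi$ has rank one, the kernel of the resolvent is
\[
(H-\lambda)^{-1}(x,y)=\frac{i\,\psi_\xi(x)\overline{\check\psi_\xi(y)}}{h'(\xi)a(\xi)}+(\text{holomorphic in }\xi).
\]
The resolvent of a self-adjoint operator has simple real poles, with residue equal to minus an orthogonal projection. So the zeros $\xi_j$ are simple, the $h(\xi_j)$ are exactly the negative eigenvalues of $H$, these are simple, and
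\begin{equation}\label{norming}
\check\psi_{\xi_j}=-ic_j\,\overline{a'(\xi_j)}\,\psi_{\xi_j},\qquad c_j=\|\psi_{\xi_j}\|_2^{-2}>0 .
\end{equation}
By \eqref{curve}, $\xi_j$ is determined by $\kappa_j=\Im\xi_j$. We order them so that $\kappa_1>\dots>\kappa_d$, and call $(\rho,\kappa_j,c_j)$ the \emph{scattering data}.

Finally extend $m$ to the strip $0\le\Im\xi\le2\pi$ by $m(x,\bar\xi+2\pi i)=\check m(x,\xi)/\overline{a(\xi)}$, $\xi\in\Sigma$. Formulas \eqref{mid}, \eqref{jump} and \eqref{norming} give the following.

\begin{proposition}\label{p:rh}
For each $x$ the function $m(x,\cdot)$ is meromorphic in this strip. Its only poles are simple ones at $\bar\xi_j+2\pi i$, with residues $-ic_j\psi_{\xi_j}(x)e^{-i\bar\xi_jx}$. Away from them it is bounded and continuous up to the boundary, and
\[
m(x,\xi+2\pi i)-m(x,\xi)=\rho(\xi)\psi_{\xi^*}(x)e^{-i\xi x},\qquad\xi\in\R .
\]
\end{proposition}

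\section{From the wave function to the tau function}

\subsection{The kernel of the scattering data}
Define
\begin{gather*}
R(y,y')=\frac1{2\pi}\int\rho(\xi)e^{i\xi^*y-i\xi y'}d\xi,\\
F(y,y')=R(y,y')+\sum_jc_je^{i\xi_jy-i\bar\xi_jy'} .
\end{gather*}
By \eqref{sym}, $F$ is a Hermitian kernel, and $R$ is a self-adjoint operator on $L^2$ with
\begin{equation}\label{Rop}
\widehat{R\phi}(\xi)=\overline{\rho(\xi)}\,\hat\phi(\xi^*),\qquad R^2=r(D)^2 .
\end{equation}
It commutes with $b(D)$ whenever $b(\xi^*)=b(\xi)$, and in particular with $H_0$.

Fix $\kappa_0\in(0,\pi)$ larger than all the $\kappa_j$. Fix a smooth positive weight $w$ with $w(y)=e^{\kappa_0y}$ for $y\le0$ and $w(y)=y$ for $y\ge2$. Let $R^{t,x}$ be the kernel obtained from $R$ by replacing $\rho$ with $\rho\,e^{i(t\omega(k)+xk)}$.

\begin{lemma}\label{l:decay}
For any rapid $\rho$ the kernel $w(y)R(y,y')w(y')$ lies in $\cS(\R^2)$. For each $\epsilon>0$, the kernel $wR^{t,x}w$ tends to zero in $\cS(\R^2)$ as $x\to+\infty$ with $0\le\epsilon t\le x$.
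\end{lemma}
\begin{proof}
Let $x\ge\epsilon t\ge0$. The $\xi$-derivative of the phase is
\begin{equation}\label{phase}
-\big[(1+J)(t\omega'(k)+x)+Jy+y'\big].
\end{equation}
If $y,y'\ge-x/2$, its modulus is at least $\frac13\min(1,J)(x+|y|+|y'|)$. The higher derivatives are $O(x+|y|+|y'|)$, up to powers of $\la k\ra$. Integration by parts then gives decay faster than any power of $x+|y|+|y'|$.

If $y<-x/2$, we integrate by parts against $e^{-i\xi y'}$ only. This gives $O((1+x+|y|)^l\la y'\ra^{-l})$ for every $l$, and the factor $w(y)=e^{-\kappa_0|y|}$ does the rest. The case $y'<-x/2$ is treated in the same way, with $\xi^*$ as variable. Derivatives in $y,y'$ only change the rapid amplitude.
\end{proof}

Hence $wFw\in\cS(\R^2)$, and $F$ is of trace class from $X'=wH^{-1}(\R)$ to $X=w^{-1}H^1(\R)$. Put
\[
f_z(y)=\frac1{1+e^{-2\pi(y-z)}},\qquad |\Im z|\le\tfrac12 ,
\]
where on the boundary we take the limit from inside the strip. The singularity $1/(y\pm i0)$ lies in $H^{-1}$. So multiplication by $f_z$ is a bounded operator $X\to X'$, norm continuous in the closed strip and holomorphic inside. Its norm is $O(e^{2\kappa_0|\Re z|})$ as $\Re z\to-\infty$, and tends to zero as $\Re z\to+\infty$. For real $x$ and $0<\Im\xi<2\pi$ we have
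\begin{equation}\label{fermi}
\begin{gathered}
f_{x-i/2}-f_{x+i/2}=i\delta_x,\\
\int f_{x-i/2}(y)e^{i\xi y}dy=e^{i\xi x}\beta(\xi),\qquad \beta(\xi)=\frac{i}{1-e^{-\xi}} .
\end{gathered}
\end{equation}

\subsection{The Gelfand--Levitan equation}
Proposition~\ref{p:rh} implies
\begin{align*}
m(x,\xi)=1&-\frac1{2\pi}\int\rho(\eta)\psi_{\eta^*}(x)e^{-i\eta x}\beta(\xi-\eta)\,d\eta\\
&-\sum_jc_j\psi_{\xi_j}(x)e^{-i\bar\xi_jx}\beta(\xi-\bar\xi_j).
\end{align*}
Indeed both sides have the same residues and, by Plemelj's formula, the same jump. Their difference is therefore a bounded entire function, and by \eqref{lim} it vanishes as $\Re\xi\to-\infty$. Put
\[
N(x,y)=\frac1{2\pi}\int\rho(\eta)\psi_{\eta^*}(x)e^{-i\eta y}d\eta+\sum_jc_j\psi_{\xi_j}(x)e^{-i\bar\xi_jy},
\]
so that $N(x,\cdot)\in X$. By \eqref{fermi} the formula for $m$ becomes
\begin{equation}\label{dress}
\psi_\xi(x)=e^{i\xi x}-\int N(x,y)f_{x-i/2}(y)e^{i\xi y}dy,\qquad\xi\in\Sigma .
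\end{equation}
We substitute \eqref{dress} in the definition of $N$, and we also let $\Re\xi\to+\infty$ in the formula for $m$. This gives
\begin{gather}
N(x,y)+\int N(x,s)f_{x-i/2}(s)F(s,y)\,ds=F(x,y),\label{glm}\\
1-iN(x,x)=e^{-i\int_x^\infty u}.\label{diag}
\end{gather}

\subsection{The tau function}
We define
\[
\tau(z)={\det}_X(1+Ff_z),\qquad|\Im z|\le\tfrac12 .
\]
It is continuous, and holomorphic inside the strip. For real $z$ it equals the determinant of $1+f_z^{1/2}Ff_z^{1/2}$ on $L^2$. The proof of the next lemma uses the monodromy of the logarithm: the function $e^{2\pi y}$ commutes with $\Lambda$, but conjugation by it shifts $D$ by $2\pi i$.

\begin{lemma}\label{l:van}
The function $\tau$ has no zeros. In particular $N(x,\cdot)$ is the only solution of \eqref{glm} in $X$.
\end{lemma}
\begin{proof}
Let $n\in X$ satisfy $n+F\chi=0$, where $\chi=f_zn$. Then $\la n,f_zn\ra=-\la\chi,F\chi\ra$ is real. If $0<|\Im z|<1/2$, then $\Im f_z$ has constant sign, so $n=0$. If $z$ is real, then $\la\chi,F\chi\ra\ge-\|\chi\|^2$ and $0<f_z<1$, so again $n=0$.

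Let $z=x\pm i/2$. After a translation we may take $x=0$. By \eqref{fermi}, $n(0)=0$. Apply Lemma~\ref{l:decay} to the rapid functions $\rho e^{-s\xi^*}$, $0\le s\le1/2$. It shows that $n=-F\chi$ is holomorphic in $0\le\Im y\le1/2$, with $w\,n(\cdot+is)$ bounded in $\cS$. So $\chi=n/(1-e^{-2\pi y})$ is holomorphic there too. It decays rapidly at $+\infty$, it is $O(e^{(2\pi-\kappa_0)y})$ at $-\infty$, and
\begin{equation}\label{hom}
\chi+R\chi+\sum_jc_j\la e_{\xi_j},\chi\ra e_{\xi_j}=e^{-2\pi y}\chi .
\end{equation}
Apply to \eqref{hom} the functional
\[
\mathcal E(\phi)=\int\bar\chi\,(D-1)\phi\,dy+\int\overline{\chi(y+i/2)}\,\phi(y+i/2)\,dy .
\]
All the integrals converge, since $\kappa_0<\pi$. On $\chi$ and $R\chi$ this functional is the quadratic form of $H_0$ paired with $\chi$. These two values are real, because $R$ is self-adjoint and commutes with $H_0$. A shift of contour gives $\mathcal E(e_{\xi_j})=h(\xi_j)\la\chi,e_{\xi_j}\ra$, so the sum also contributes a real number. On the right-hand side the second integral of $\mathcal E$ is real, and the first has imaginary part $\pi\int e^{-2\pi y}|\chi|^2$. Hence $\chi=0$.
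\end{proof}

Let $n=\overline{N(x,\cdot)}$. The conjugate of \eqref{glm} reads $(1+Ff_{x+i/2})n=F\delta_x$. So, by \eqref{fermi},
\[
1+Ff_{x-i/2}=(1+Ff_{x+i/2})\big(1+i\,n\la\delta_x,\cdot\ra\big).
\]
Taking determinants and using \eqref{diag} we obtain the first part of the following theorem.

\begin{theorem}\label{t:tau}
For every real $u\in\cS$, every real $x$ and every $z$ with $|\Im z|\le1/2$,
\begin{gather}
\frac{\tau(x+i/2)}{\tau(x-i/2)}=e^{-i\int_x^\infty u},\label{ratio}\\
\log\tau(z)=\frac1{2\pi}\int u(y)\log\big(1+e^{2\pi(y-z)}\big)\,dy .\label{logtau}
\end{gather}
\end{theorem}
\begin{proof}
Let $\ell$ be the right-hand side of \eqref{logtau}. Then $\ell(x+i/2)-\ell(x-i/2)=-i\int_x^\infty u$. By Lemma~\ref{l:van} we can define $\log\tau$ in the closed strip so that it tends to $0$ as $\Re z\to+\infty$, as $\ell$ does. By \eqref{ratio}, $\log\tau-\ell$ takes equal values on the two boundary lines. So it is an entire function of $q=e^{-2\pi z}$ which vanishes at $q=0$. Since $\log|\tau|\le\|Ff_z\|_1$, its real part is at most $C(1+|q|^{\kappa_0/\pi})$. As $\kappa_0<\pi$, it vanishes identically.
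\end{proof}

\begin{remark}
An equation of Gelfand--Levitan type for ILW was derived formally in \cite{KAS}. Formula \eqref{logtau} is the analogue of Dyson's formula \cite{Dys} for KdV, with the indicator function of a half-line replaced by the Fermi function $f_z$. Determinants with this weight are familiar from the KPZ equation \cite{ACQ}.
\end{remark}

\subsection{The bilinear identity}
Let $\cT$ be the space of functions $\sigma$ with $\hat\sigma\in C_c^\infty(\R\setminus\{0\})$. The operator with symbol $m$ is
\[
P\sigma(x)=\frac1{2\pi}\int\psi_\xi(x)\hat\sigma(\xi)\,d\xi,\qquad\sigma\in\cT .
\]
For real $z$ let $\cD=L^2(f_z^{-1}dy)$, with norm $\|\chi\|_\cD^2=\|\chi\|^2+e^{2\pi z}\|e^{-\pi y}\chi\|^2$. By the Paley--Wiener theorem, the Fourier transform identifies $\cD$ with the Hardy space of the strip $-\pi<\Im\xi<0$. Consider the form
\[
\mathcal Q(\chi)=\|\chi\|_\cD^2+\la\chi,R\chi\ra+\sum_jc_j|\hat\chi(\bar\xi_j)|^2\ \ge\ \la\chi,(1-r(D))\chi\ra .
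\]
The identity we need is $P^*f_zP=(f_z^{-1}+F)^{-1}$, in the following sense.

\begin{proposition}\label{p:bil}
For real $z$ and $\sigma\in\cT$,
\begin{equation}\label{bil}
\int f_z|P\sigma|^2=\max_{\chi\in\cD}\big(2\Re\la\sigma,\chi\ra-\mathcal Q(\chi)\big).
\end{equation}
Moreover $\|P\sigma\|^2\le\la\sigma,(1-r(D))^{-1}\sigma\ra$ and $HP\sigma=PH_0\sigma$.
\end{proposition}
\begin{proof}
For $|\Im z|\le1/2$ put $\sigma_z=(1+Ff_z)^{-1}\sigma\in X$ and $\cM(z)=\la\sigma,f_z\sigma_z\ra$. For real $z$ the function $\chi=f_z\sigma_z\in\cD$ solves $(f_z^{-1}+F)\chi=\sigma$. So $\cM(z)$ is the maximum in \eqref{bil}, and
\[
0\le\cM(z)\le\la\sigma,(1-r(D))^{-1}\sigma\ra .
\]
Also $\cM(z)\to0$ as $z\to+\infty$. For complex $z$ we have $\Im\cM(z)=\Im\la\sigma_z,f_z\sigma_z\ra$, whose sign is opposite to that of $\Im z$. Thus $\cM$ is a Stieltjes function of $e^{2\pi z}$, which gives
\[
\cM(z)=\int_{(0,\infty)}\frac{d\mu(s)}{s+e^{2\pi z}}
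\]
for a positive measure $\mu$. There is no constant term, since $\cM\to0$, and no atom at $s=0$, since $\cM$ is bounded for real $z$.

Now apply $\int N(x,y)f_{x-i/2}(y)(\cdot)\,dy$ to the equation for $\sigma_{x-i/2}$. By \eqref{glm} and \eqref{dress} we get $\sigma_{x-i/2}(x)=P\sigma(x)$. So \eqref{fermi} gives $\Im\cM(x-i/2)=\frac12|P\sigma(x)|^2$. As $\cM$ is continuous up to the boundary, Stieltjes inversion yields $d\mu=s|P\sigma(x)|^2dx$ with $s=e^{2\pi x}$. This is \eqref{bil}. Letting $z\to-\infty$ gives the bound on $\|P\sigma\|$. Finally \eqref{meq} shows that $h\,\widehat{P\sigma}$ is the Fourier transform of $uP\sigma+PH_0\sigma\in L^2$.
\end{proof}

\section{The Sato equation and the evolution of the data}

By \cite{ABFS}, real Schwartz data generate a unique global solution of \eqref{ilw} lying in every Sobolev space, and its $H^1$ norm is bounded in time. The solution belongs to $C^1(\R;\cS)$. Indeed $\omega$ is smooth, with derivatives of polynomial growth, and $[x^j,\omega(D)]$ is a combination of the operators $\omega^{(l)}(D)x^{j-l}$ with $l\ge1$. So the weighted energy estimates close by induction on $j$.

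Let $u$ be such a solution, and put
\[
V=-2\frac{D}{1-\Lambda}\,u,\qquad \cA=D^2+2(1-\zeta)D .
\]
Then $V$ and $\Lambda V=V+2Du$ lie in $\cS$, and \eqref{ilw} reads $u_t+iD(Du+V+2u+u^2)=0$. We claim that $m$ satisfies the Sato equation
\begin{equation}\label{sato}
\partial_tm+i(\cA+V)m=0 .
\end{equation}
Outside a compact set, both $\hat m$ and $e^{-\eta}\hat m$ decay rapidly. Hence $\Lambda(Vm)=(\Lambda V)(\Lambda m)$, where $\zeta\Lambda m=um-Dm+\zeta m$ by \eqref{meq}. Consequently $p(D)(Vm)\in\cS$, $Vm=G_\xi\,p(D)(Vm)$, and
\[
p(D)(Vm)-uVm=(DV)m+2(Du)(um-Dm+\zeta m).
\]
Let $n$ be the left-hand side of \eqref{sato}. From $m=1+G_\xi um$ we get
\begin{align*}
n-G_\xi un&=G_\xi\big(u_tm+i[\cA,u]m+ip(D)(Vm)-iuVm\big)\\
&=G_\xi\Big(\big(u_t+iD(Du+V+2u+u^2)\big)m\Big)=0 .
\end{align*}
So $n=0$, by Lemma~\ref{l:inv}. The same argument applies to $\check m$, with $\bar\zeta$ in place of $\zeta$.

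Put $\Omega(\xi)=(1-\zeta)^2-\lambda^2$. For real $\lambda$, equation \eqref{sato} says that the operator $\partial_t+i(D^2-2\lambda D+V)$ multiplies $\psi_\xi$ by $i\Omega(\xi)$ and $\check\psi_\xi$ by $i\Omega(\bar\xi)$. Apply this operator to \eqref{jump}, where $\psi_\xi$ and $\psi_{\xi^*}$ are linearly independent. We find $\partial_ta=0$ on $\R$, hence on $\Sigma$, and $\partial_t\rho=i(\Omega(\xi)-\Omega(\xi^*))\rho$. Applied to \eqref{norming} it gives $\partial_tc_j=2c_j\Im\Omega(\xi_j)$. Using \eqref{omega} and \eqref{curve} we have proved the following.

\begin{theorem}\label{t:ist}
Along a real Schwartz solution of ILW the $\kappa_j$ are constant, and
\[
\rho(\xi,t)=\rho(\xi,0)e^{it\omega(k)},\qquad c_j(t)=c_j(0)e^{2\kappa_jv(\kappa_j)t}.
\]
The solution is recovered at all times from the determinant of these data, as $u=-i\partial_x\log\big(\tau(x+i/2)/\tau(x-i/2)\big)$.
\end{theorem}

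\section{From the tau function to soliton resolution}

Write $v_j=v(\kappa_j)$, so that $v_1>\dots>v_d>0$. Let $\Gamma_0=1$, and let $\Gamma_j>0$ be the $j$-th leading principal minor of the Gram matrix
\[
\int f_0\,\bar e_{\xi_l}e_{\xi_{l'}}=\frac{i}{2\sinh\frac12(\xi_{l'}-\bar\xi_l)} .
\]
Define $b_j$ by $e^{2\kappa_jb_j}=c_j(0)\Gamma_j/\Gamma_{j-1}$.

\begin{theorem}\label{t:res}
Let $u$ be the solution of ILW with arbitrary real Schwartz initial datum. Then
\[
\lim_{t\to+\infty}\ \sup_{x\in\R}\Big|u(x,t)-\sum_{j=1}^dQ_{\kappa_j}(x-v_jt-b_j)\Big|=0 .
\]
\end{theorem}

Take any sequences $t_n\to+\infty$ and $x_n\in\R$, and put $u_n=u(x_n+\cdot\,,t_n)$. By the $H^1$ bound, along a subsequence $u_n$ converges locally uniformly to some $u_\infty\in H^1$. We may also assume that $x_n/t_n\to\nu$ and $x_n-v_jt_n-b_j\to y_j$, with limits in $[-\infty,\infty]$. At most one $y_j$ is finite. It suffices to prove that $u_\infty=Q_{\kappa_j}(\cdot+y_j)$ if $y_j$ is finite, and that $u_\infty=0$ if none is.

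Translating the potential translates the wave functions. So, by Theorem~\ref{t:ist}, the scattering data of $u_n$ give the operator $R_n=R^{t_n,x_n}$ and the constants
\[
c_{j,n}=c_j(0)e^{-2\kappa_j(x_n-v_jt_n)} .
\]
The function $r$ does not depend on $n$. We write $\tau_n$, $P_n$, $\mathcal Q_n$ for the objects attached to $u_n$.

\subsection{The soliton region}
Let $\nu>0$, and let $z$ range over a compact subset of $\R$. By Lemma~\ref{l:decay}, $f_z^{1/2}R_nf_z^{1/2}\to0$ in trace norm. The finite rank part of $F$ is a non-negative operator. Hence $\tau_n/\tau_n^0\to1$, where $\tau_n^0$ is the determinant of that part alone:
\[
\tau_n^0(z)=\sum_{S\subset\{1,\dots,d\}}\Gamma_S\prod_{j\in S}c_{j,n}e^{-2\kappa_jz}.
\]
Here the $\Gamma_S>0$ are the principal minors of the Gram matrix.

If $y_j$ is finite, then $c_{l,n}\to\infty$ for $l<j$ and $c_{l,n}\to0$ for $l>j$, so two terms dominate. Up to an affine function of $z$, $\log\tau_n$ then converges to $\log(1+e^{-2\kappa_j(z+y_j)})$. If no $y_j$ is finite, one term dominates and the limit is $0$. By \eqref{logtau}, $(\log\tau_n)''=f_0'*u_n$. So $f_0'*u_\infty$ equals $\kappa_j^2\operatorname{sech}^2\kappa_j(z+y_j)$ in the first case and $0$ in the second. The Fourier transforms of $f_0'$, $Q_\kappa$ and $\kappa^2\operatorname{sech}^2\kappa z$ are
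\[
\frac{\eta}{2\sinh(\eta/2)},\qquad\frac{2\pi\sinh(\eta/2)}{\sinh(\pi\eta/2\kappa)},\qquad\frac{\pi\eta}{\sinh(\pi\eta/2\kappa)} .
\]
The first never vanishes, so $u_\infty$ is as claimed.

\subsection{The limit of the bilinear identity}
From now on $\nu\le0$, so that all $c_{j,n}\to\infty$. We must show that $u_\infty=0$. Put
\[
I=\{\xi:\omega'(k)+\nu<0\},\qquad Z=\{0\}\cup\{\xi:\omega'(k)+\nu=0\}.
\]
Both sets are invariant under $\xi\mapsto\xi^*$, and $Z$ is discrete. For $E\subset\R$ let $\Pi_E=1_E(D)$. We say that a bounded sequence in $L^2$ \emph{escapes to $\pm\infty$} if its norm on each half-line $\{\pm y<L\}$ tends to zero.

\begin{lemma}\label{l:esc}
For $\phi\in L^2$, the sequence $R_n\Pi_I\phi$ escapes to $+\infty$ and $R_n(1-\Pi_I)\phi$ escapes to $-\infty$. In particular $R_n\to0$ weakly.
\end{lemma}
\begin{proof}
By density we may assume that $\hat\phi$ is smooth, with compact support disjoint from $Z$. The phase of $R_n\phi(y)$ has derivative \eqref{phase}, with $y'=0$. On the relevant half-line, and for large $n$, its modulus is at least $c(t_n+|x_n|+|y|)$. The higher derivatives are $O(t_n+|x_n|+|y|)$. Now integrate by parts.
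\end{proof}

Let $W$ be a function on $\R$ with $1-r\le W\le1$. By \eqref{rbound} there is a bounded outer function $O_W$ in the strip $-\pi<\Im\xi<0$, positive at $-i\pi/2$, with $|O_W|^2=W$ on $\R$ and $|O_W|=1$ on $\R-i\pi$. Let $B$ be the Blaschke product of this strip with zeros $\bar\xi_1,\dots,\bar\xi_d$. Then $O_W(D)$ and $B(D)$ act on $\cD$, and
\begin{equation}\label{outer}
\begin{gathered}
\|O_W(D)\chi\|_\cD^2=\la\chi,W(D)\chi\ra+e^{2\pi z}\|e^{-\pi y}\chi\|^2,\\
\|B(D)\chi\|_\cD=\|\chi\|_\cD .
\end{gathered}
\end{equation}
On $\R$ put $s_W=\overline{B/O_W}$. Finally let $W_0=1-r^21_I$ and $s=s_{W_0}$.

\begin{proposition}\label{p:lim}
For real $z$ and $\sigma\in\cT$, $\ \int f_z|P_n\sigma|^2\to\int f_z|s(D)\sigma|^2$.
\end{proposition}
\begin{proof}
Let $K\subset\R\setminus Z$ be compact and invariant under $\xi\mapsto\xi^*$. Let $W^\pm=W_0$ on $K$, and $W^+=1$, $W^-=1-r$ off $K$. Write $O^\pm$, $s^\pm$ for the corresponding functions, and $\cM_n$ for the two equal sides of \eqref{bil}. We prove that
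\begin{equation}\label{two}
\int f_z|s^+(D)\sigma|^2\le\liminf\cM_n,\qquad\limsup\cM_n\le\int f_z|s^-(D)\sigma|^2 .
\end{equation}
This suffices. As $K$ increases to $\R\setminus Z$, $\log W^\pm\to\log W_0$ in $L^2$ by \eqref{rbound}. So $s^\pm\to s$ in measure on the support of $\hat\sigma$, and they are uniformly bounded there.

We will use the following consequence of $R_n^2=r(D)^2$ and of the weak convergence $R_n\to0$. For $\phi\in L^2$ and $\phi_n=\phi-R_n\Pi_{K\cap I}\phi$,
\begin{equation}\label{gain}
\la\phi_n,(1+R_n)\phi_n\ra\to\la\phi,W^+(D)\phi\ra .
\end{equation}

\emph{The lower bound.} The function $O^+$ is bounded away from zero. Put $\chi=(B/O^+)(D)\big(f_z\,s^+(D)\sigma\big)\in\cD$. Then $\hat\chi(\bar\xi_j)=0$. Both $\la\sigma,\chi\ra$ and $\|O^+(D)\chi\|^2_\cD$ equal $\int f_z|s^+(D)\sigma|^2$.

By Lemma~\ref{l:esc} there are $L_n\to+\infty$ such that $\theta_n=1_{\{y>L_n\}}R_n\Pi_{K\cap I}\chi$ differs from $R_n\Pi_{K\cap I}\chi$ by $o(1)$ in $L^2$. Then $\theta_n\to0$ weakly, $\|e^{-\pi y}\theta_n\|\to0$ and $\hat\theta_n(\bar\xi_j)\to0$. Adding to $\chi-\theta_n$ an $o(1)$ combination of $d$ fixed elements of $\cD$, we obtain $\chi_n$ with $\hat\chi_n(\bar\xi_j)=0$. By \eqref{gain} and \eqref{outer}, $\mathcal Q_n(\chi_n)\to\|O^+(D)\chi\|_\cD^2$. Also $\la\sigma,\chi_n\ra\to\la\sigma,\chi\ra$. Using $\chi_n$ in \eqref{bil} gives the first inequality in \eqref{two}.

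\emph{The upper bound.} Now let $\chi_n$ be the maximizer in \eqref{bil}, so that $\mathcal Q_n(\chi_n)=\cM_n$ is bounded. As $W^-\le C_K(1-r)$, the functions $\tilde\chi_n=O^-(D)\chi_n$ are bounded in $\cD$. Pass to a subsequence which realizes the upper limit and along which $\tilde\chi_n\to\tilde\chi$ weakly in $\cD$. Since $c_{j,n}\to\infty$, the transform of $\tilde\chi$ vanishes at each $\bar\xi_j$. So $\tilde\chi=B(D)\chi'$ with $\chi'\in\cD$, and $\la\sigma,\chi_n\ra\to\la s^-(D)\sigma,\chi'\ra$. We claim that
\begin{equation}\label{lsc}
\liminf\mathcal Q_n(\chi_n)\ge\|\tilde\chi\|^2_\cD=\|\chi'\|_\cD^2 .
\end{equation}
Granting this, $\limsup\cM_n\le2\Re\la s^-(D)\sigma,\chi'\ra-\|\chi'\|_\cD^2$, which is at most $\int f_z|s^-(D)\sigma|^2$.

To prove \eqref{lsc}, split $\la\chi_n,(1+R_n)\chi_n\ra$ according to $\Pi_K$, which commutes with $R_n$. The part off $K$ is at least $\|(1-\Pi_K)\tilde\chi_n\|^2$, because $R_n\ge-r(D)$. Also $\|e^{-\pi y}\chi_n\|=\|e^{-\pi y}\tilde\chi_n\|$. Weak lower semicontinuity takes care of these two terms.

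For the part on $K$, let $\phi=\Pi_KO^-(D)^{-1}\tilde\chi$ be the weak limit of $\Pi_K\chi_n$, and define $\phi_n$ as in \eqref{gain}. Since $1+R_n\ge0$,
\[
\la\Pi_K\chi_n,(1+R_n)\Pi_K\chi_n\ra\ge2\Re\la(1+R_n)\phi_n,\chi_n\ra-\la\phi_n,(1+R_n)\phi_n\ra .
\]
Here $(1+R_n)\phi_n=W_0(D)\phi+R_n\Pi_{K\setminus I}\phi$. By \eqref{Rop}, there is $\phi'\in L^2$, independent of $n$, such that
\[
\la R_n\Pi_{K\setminus I}\phi,\chi_n\ra=\la R_n\Pi_{K\setminus I}\phi',\tilde\chi_n\ra .
\]
This tends to zero. Indeed the first factor escapes to $-\infty$, while $\tilde\chi_n$ is bounded in $L^2$ and has norm $O(e^{-\pi L})$ on $\{y<-L\}$. With \eqref{gain}, the lower limit of the part on $K$ is therefore at least $\la\phi,W_0(D)\phi\ra=\|\Pi_K\tilde\chi\|^2$. This proves \eqref{lsc}.
\end{proof}

\subsection{The radiation region}
By Proposition~\ref{p:bil}, the $P_n$ are uniformly bounded on functions whose Fourier transform is supported in a fixed compact subset of $\R\setminus\{0\}$. So along a subsequence $P_n\sigma\to P_\infty\sigma$ weakly, for every $\sigma\in\cT$. The relation $(H_0-u_n)P_n\sigma=P_nH_0\sigma$ bounds $P_n\sigma$ in the domain of $H_0$. Hence the convergence is locally uniform, and
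\begin{equation}\label{inter}
(H_0-u_\infty)P_\infty\sigma=P_\infty H_0\sigma .
\end{equation}
Apply Proposition~\ref{p:lim} at two points $z,z'$ and subtract. As $f_z-f_{z'}$ decays at both ends, we get
\[
\int(f_z-f_{z'})\big(|P_\infty\sigma|^2-|s(D)\sigma|^2\big)=0 .
\]
So the convolution of the bracket with $f_0'$ vanishes, and $|P_\infty\sigma|=|s(D)\sigma|$.

For $\sigma\ne0$ the function $s(D)\sigma$ is entire and not identically zero. By polarization there is then a single function $g$, with $|g|=1$, such that $P_\infty\sigma=g\,s(D)\sigma$ for all $\sigma\in\cT$. The functions $s(D)\sigma$ form a core for $H_0$. So \eqref{inter} gives
\[
(H_0-u_\infty)(g\phi)=gH_0\phi
\]
for all $\phi$ in the domain of $H_0$. Replace $\phi$ by $e^{ibx}\phi$, with $b\in\R$. Then
\[
(D-u_\infty)(g\phi)-gD\phi=e^{-b}\big(g\Lambda\phi-\Lambda(g\phi)\big)
\]
for every $b$, so both sides vanish. The unitary operator $g$ thus commutes with the self-adjoint operator $\Lambda$, and hence with all translations. So $g$ is constant, and the left-hand side gives $u_\infty=0$. Theorem~\ref{t:res} is proved.

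\begin{remark}
The function $O_{W_0}$ plays the role of the scalar factor in the asymptotic analysis of Zakharov--Manakov and Deift--Zhou \cite{ZM,DZ}. The two bounds \eqref{two} are an instance of Mosco convergence \cite{Mos}, and the study of limits of translates is modelled on Remling's work \cite{Rem}. The argument treats the threshold $\xi=0$ together with the other frequencies, but it gives neither a rate of decay nor the profile of the radiation.
\end{remark}

\end{document}
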